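# Open image and zero density theorems for arboreal Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results about arboreal Galois representations over number fields, none of which uses the *abc* conjecture. For every rational map that is not postcritically finite and every eventually stable base point, the preimage fields grow doubly exponentially. For $x^2+c$ with $c\in\mathbb Z\setminus\{0,-2\}$, the primes modulo which a given orbit meets a given point have density zero; in any degree, the same holds for eventually stable base points if the map has a free critical point. For $x^2+c$ with $c\ne-2$ and strictly preperiodic critical point, the image is open in the generic group at every base point that is neither periodic nor postcritical. For a periodic critical point we determine exactly when the image is open, and disprove a conjecture of Ahmad, Benedetto, Cain, Carroll and Fang.

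## 1. Introduction

Let $K$ be a number field, $f\in K(x)$ a map of degree $d\ge2$, and $\alpha\in\mathbb P^1(K)$. The absolute Galois group of $K$ acts on the tree $T=\bigsqcup_n f^{-n}(\alpha)$. Let $G\le\operatorname{Aut}T$ be its image, and put $K_n=K(f^{-n}(\alpha))$. Since Odoni [O1, O2], the subject has had two main questions. How large is $G$? And, for $\beta\in\mathbb P^1(K)$, does the set
$$\mathcal P(f,\alpha,\beta)=\{\mathfrak p:\ f^n(\beta)\equiv\alpha \bmod \mathfrak p\text{ for some $n$ with }f^n(\beta)\neq\alpha\}$$
have density zero?

### Terminology

A point is *postcritical* if it equals $f^j(\gamma)$ with $\gamma$ critical and $j\ge1$. The map is *PCF* if there are finitely many such points.

A critical point $\gamma$ is *free* if its orbit is infinite and $f^{-j}(f^j(\gamma))$ has exactly $d^j-1$ points for each $j\ge1$. For example, a simple critical point is free if its orbit is infinite and avoids the other critical orbits. Every non-PCF quadratic polynomial has a free critical point.

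The pair $(f,\alpha)$ is *eventually stable* if $\alpha$ is not periodic and the number of Galois orbits on $f^{-n}(\alpha)$ is bounded. This is unaffected by finite extension of $K$. By Jones and Levy [JL, Theorems 1.3 and 1.7], it holds in these cases:

* $f=x^2+c$, where $c$ is integral at some prime above $2$, and $\alpha$ is any non-periodic point;
* $f$ is a polynomial and $\alpha\in K$ is non-integral at some prime of good reduction.

It can fail for non-periodic $\alpha$ when $f$ is a power map [Tu].

For a vertex $p$, let $T_p$ be the subtree rooted at $p$, and let $G^p\le \operatorname{Aut}T_p$ be the group attached to $(f,p)$ over $K(p)$. "For deep $p$" means "for all $p$ of sufficiently large level".

Let $W$ be the automorphism group of the regular $d$-ary tree, and write $H[n]$ for the image of a group $H$ on the first $n$ levels. The *Hausdorff dimension* of a closed $H\le W$ is $\dim H=\liminf \log|H[n]|/\log|W[n]|$. We call $H$ *weakly branch* if it is transitive on every level and every subtree $T_w$ supports a nontrivial element of $H$.

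Finally, $\operatorname{FPP}(G)$ is the Haar measure of the set of elements that fix an end of $T$.

### Previous results

*Size.* Jones conjectured that for quadratic maps $G$ has finite index in $W$, with a short list of exceptions [J2, Conjecture 3.11]. This is known for special families, such as those of [O2, St]. For general non-PCF quadratic and cubic polynomials, finite index theorems assume eventual stability together with *abc* or Vojta's conjecture [GNT, BT].

The unconditional results for general base points are much weaker. Abelian images were classified in 2026 [JSX, F+], and Pagano [Pa] proved singly exponential lower bounds for $[K_n:K]$ for unicritical polynomials. See [LP] for the dimension problem.

For PCF quadratic polynomials, Pink [Pi] computed the generic group. Benedetto, Ghioca, Juul and Tucker [BGJT] showed that $G$ equals it for $\alpha$ outside a thin set. For $x^2-1$, finite index was conjectured for all but finitely many $\alpha\in K$ [ABCCF, Conjecture 1].

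*Density.* Jones [J1] proved density zero for quadratic polynomials when, besides an irreducibility hypothesis, either $\alpha$ is strictly preperiodic or the critical orbit is a rigid divisibility sequence. For $x^2+c$ with $c\in\mathbb Z\setminus\{-1\}$ this covers $\alpha=0$. Hamblen, Jones and Madhu [HJM] treated $x^d+c$, again with $\alpha=0$. Recent theorems [FR, Ra] give $\operatorname{FPP}=0$ for a transcendental base point, and rely on finite index to pass to algebraic ones.

*Wildness.* Lukina [Lu] proved that finite index in $W$ makes the action on the ends of $T$ wild.

### New results

**Theorem A.** *Suppose $f$ is not PCF and $(f,\alpha)$ is eventually stable.*

1. *For deep $p$, the group $G^p$ is weakly branch and $\dim G^p>0$. Hence $G$ is not virtually solvable, and $[K_n:K]\ge\exp(\varepsilon d^n)$ for some $\varepsilon>0$ and all large $n$.*
2. *If $f$ has a free critical point, then $\operatorname{FPP}(G)=0$, and $\mathcal P(f,\alpha,\beta)$ has density zero for every $\beta$.*
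3. *If $f$ has a free critical point and $d$ is prime, then $\dim G^p=1$ for deep $p$.*

**Theorem B.** *Suppose $f=x^2+c$ is not PCF, $(f,\alpha)$ is eventually stable, and $\alpha$ is not postcritical. Then $\dim G=1$. That is, $[K_n:K]=2^{(1-o(1))2^n}$.*

Now let $f=x^2+c$ be PCF, with distinct finite postcritical points $c_i=f^i(0)$, $1\le i\le r$. Let $A$ and $\Gamma$ be the groups attached to $(f,t)$ over $K(t)$ and $\overline K(t)$, where $t$ is transcendental. If $\alpha$ is not postcritical, specialization embeds $G$ in $A$. Let $R_m(\alpha)$ be the rank of the multiplicative group generated by all $p-c_i$ with $p\in f^{-m}(\alpha)$, and define $R_m(t)$ in the same way.

**Theorem C.** *Let $f=x^2+c$ be PCF with $c\ne0,-2$, and let $\alpha$ be neither periodic nor postcritical.*

1. *If $0$ is strictly preperiodic, then $G$ has finite index in $A$.*
2. *If $0$ is periodic, then $[A[n]:G[n]]\le2^{O(n)}$, so $\dim G=\dim A$. The index of $G$ in $A$ is finite if and only if $R_m(\alpha)=R_m(t)$ for all $m$.*

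Take $f=x^2-1$ and $\alpha=f^m(-2)$. The vertex $p=-2$ has $p-c_1=-1$, so $R_m(\alpha)<R_m(t)$. The index is therefore infinite for $\alpha=-2,3,8,63,\dots$, and [ABCCF, Conjecture 1] is false.

**Theorem D.** *Let $f=x^2+c$, where $c\in K\setminus\{0,-2\}$ is integral at some prime above $2$. Then $\mathcal P(f,\alpha,\beta)$ has density zero for all $\alpha,\beta\in K$.*

For $c=0$ the density can be $1/3$ [J1, §1].

**Corollary E.** *Let $f$ be a polynomial over a number field, and assume as in [Lu] that every $f^n-\alpha$ is irreducible. If $f$ is not PCF, the associated Cantor action is wild. If $d=2$, the action is stable if and only if $f$ is conjugate to $x^2$ or $x^2-2$.*

Eventual stability is a hypothesis in Theorems A and B, and we do not prove Jones's finite index conjecture. Theorems C and D need no such hypothesis.

### Method

The usual approach studies $K_{n+1}/K_n$ and needs primitive prime divisors. We instead fix a depth $k$, move the base point to a deep vertex $p$, and study $G^p[k]$. This involves only fixed curves.

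In the non-PCF case, Faltings' theorem then supplies enough inertia. Its use on critical orbits follows [J1, FP]. In the PCF case we use wild ramification at $2$. Commutator arguments turn this information at bounded depth into information about the whole tree.

## 2. Preliminaries

Subgroups are closed, $H'$ is the closed commutator subgroup, and $[g,x]=gxg^{-1}x^{-1}$. For $H\le\operatorname{Aut}T$ we use the following notation:

* $H_p$ is the stabilizer of $p$, and $H^p$ is its image in $\operatorname{Aut}T_p$;
* $H(n)$ is the pointwise stabilizer of level $n$;
* $\operatorname{Rist}_H(p)$ consists of the elements supported in $T_p$, and is viewed as a normal subgroup of $H^p$.

The *depth* of a vertex of $T_p$ is its distance from $p$. Ends are written $x=(x_n)_{n\ge0}$.

If $(f,\alpha)$ is eventually stable, then a deep vertex $p$ is not postcritical, because each critical orbit passes through $\alpha$ at most once. Also $G^p$ is level-transitive, because the number of orbits eventually stops growing.

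The next lemma is standard; see [Gr].

**Lemma 2.1.**

1. *If $x$ is supported in $T_w$ and $g$ moves $w$, then $[g,x]$ acts on $T_w$ as $x^{-1}$.*
2. *If $M$ moves $w$ and is normalized by a group $R$ supported in $T_w$, then $R'\le M$.*
3. *Let $H$ be weakly branch. All terms of the derived series of every $\operatorname{Rist}_H(w)$ are infinite, so $H$ is not virtually solvable. Every nontrivial $M$ normalized by $H$ contains $\operatorname{Rist}_H(w)'$ for deep $w$.*

*Proof.* The element $gxg^{-1}$ is supported in $T_{gw}$. This gives (1), and also $[[g,x],y]=[x^{-1},y]$ for $x,y\in R$, which gives (2).

By (1) and induction, all the derived terms in (3) are nontrivial. Each contains the corresponding terms for all descendants of $w$, so each is infinite. An open subgroup contains some $\operatorname{Rist}_H(w)$, so it is not solvable. Finally, by transitivity $M$ moves every deep vertex, and (2) applies. ∎

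**Lemma 2.2.** *If $G$ has $N$ orbits on level $n$, then $\operatorname{FPP}(G)\le N\max_p\operatorname{FPP}(G^p)$, where $p$ runs over level $n$. If $\operatorname{FPP}(G)=0$, then every $\mathcal P(f,\alpha,\beta)$ has density zero.*

*Proof.* We have $\operatorname{FPP}(G)\le\sum_p[G:G_p]^{-1}\operatorname{FPP}(G^p)$ and $\sum_p[G:G_p]^{-1}=N$.

The second statement is Odoni's observation. Fix $m$. For all but finitely many $\mathfrak p\in\mathcal P(f,\alpha,\beta)$, the points of $f^{-m}(\alpha)$ stay distinct modulo a prime above $\mathfrak p$, and one of them is congruent to a point of the orbit of $\beta$. Frobenius fixes that vertex. Apply Chebotarev's theorem and let $m\to\infty$. ∎

**Lemma 2.3.** *Let $L_0\subset L_1\subset\cdots$ be a tower of quadratic extensions of number fields in which no $L_{i+2}/L_i$ is Galois. Then the $L_i$ are the only finite extensions of $L_0$ in $\bigcup L_i$.*

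*Proof.* Suppose $F$ is another one, and take $j$ maximal with $L_j\subset F$. The Galois closure of $F/L_j$ has a $2$-group as Galois group. So $F$ contains a quadratic extension $E\ne L_{j+1}$ of $L_j$. Take $i$ minimal with $E\subset L_{i+1}$; then $i>j$. The field $L_{i+1}$ is the compositum of the quadratic extensions $L_i$ and $L_{i-1}E$ of $L_{i-1}$. It is therefore Galois over $L_{i-1}$, a contradiction. ∎

## 3. Inertia at deep vertices

In Sections 3 and 4, $f$ is not PCF and $(f,\alpha)$ is eventually stable.

For $x,y\in\mathbb P^1$ put $i_{\mathfrak q}(x,y)=\operatorname{ord}_{\mathfrak q}(x_0y_1-x_1y_0)$, using $\mathfrak q$-primitive homogeneous coordinates. At a prime of good reduction, Gauss's lemma gives
$$i_{\mathfrak q}(f^n(x),y)=\sum_{y'\in f^{-n}(y)}i_{\mathfrak q}(x,y').\tag{3.1}$$
Here the valuation is extended to $\overline{\mathbb Q}$, and preimages are counted with multiplicity.

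**Lemma 3.1.** *Let $L/K$ be finite, let $b\in\mathbb P^1(L)$ have infinite orbit, let $\ell$ be a prime, and let $S$ be a finite set of rational primes. For deep $p$ there is a prime $\mathfrak q$ of $L(p)$, not above $S$, with $\ell\nmid i_{\mathfrak q}(p,b)$.*

*Proof.* Replace $\alpha$ in turn by each vertex $q$ of one deep level, and $L$ by $L(q)$. We may then assume that $\alpha$ is not postcritical and that each level is a single Galois orbit over $L$.

Put $L'=L(f^{-3}(\alpha))$, and choose six distinct finite points $\xi_1,\dots,\xi_6\in f^{-3}(\alpha)$. Enlarge $S$ so that, outside $S$, the map $f$ has good reduction, the $\xi_j$ are integral, and the points of $f^{-3}(\alpha)$ stay distinct.

Suppose the conclusion fails for a vertex $p$ of large level $n$. By (3.1), for each prime $\mathfrak p$ of $L$ outside $S$,
$$i_{\mathfrak p}(f^n(b),\alpha)=\sum_{\mathfrak q\mid\mathfrak p}[\mathbb F_{\mathfrak q}:\mathbb F_{\mathfrak p}]\,i_{\mathfrak q}(b,p)\equiv0\pmod\ell .$$
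Put $x=f^{n-3}(b)$. At a prime of $L'$ outside $S$, at most one term of $i(f^3(x),\alpha)=\sum_\xi i(x,\xi)$ is nonzero. So every term is divisible by $\ell$. Hence
$$\varphi(x)=\prod_{j=1}^3\frac{x-\xi_{2j-1}}{x-\xi_{2j}}$$
lies in one of finitely many classes $u\,(L'^\times)^\ell$, independent of $n$.

Each curve $uy^\ell=\varphi(x)$ has genus $2\ell-2\ge2$, and the points $f^{n-3}(b)$ are distinct. By Faltings' theorem [Fa], $n$ is bounded. ∎

Fix $k$ and $p$, and let $w\in T_p$ have depth at most $k$. Say that $\tau\in G^p$ is *localized at $w$* if:

* (L1) $\tau$ fixes every vertex of depth at most $k$ that is not a strict descendant of $w$;
* (L2) $\tau$ is trivial on the whole of $T_q$ for all but at most $4d$ of the vertices $q\notin T_w$ of depth $k$.

**Proposition 3.2.** *There is an integer $\kappa\ge1$ such that, for each fixed $k$, the following hold for deep $p$.*

1. *If $w\in T_p$ has depth at most $k-\kappa$, and $u$ lies $\kappa$ levels below $w$, then some element localized at $w$ moves $u$.*
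2. *If $f$ has a free critical point, then for each $1\le j\le k$ some element of $G^p$ acts as a transposition on the vertices of depth $j$.*

*Proof.* Let $\gamma$ be a critical point with infinite orbit, chosen free if possible. Put $b_j=f^j(\gamma)$, and let $\ell$ be a prime dividing the local degree of $f$ at $\gamma$. Choose $\kappa$ so that every critical point whose orbit meets that of $\gamma$ reaches $b_\kappa$ after a positive number of steps. In particular, no $b_j$ with $j\ge\kappa$ is critical.

Fix $1\le j\le k$ and put $b=b_j$. Let $L/K$ be a finite extension containing the finite set
$$\Sigma=\bigcup_{0\le i\le k}f^{-i}(b)\ \cup\ \{f(b),\dots,f^k(b)\}.$$
Let $S$ contain the primes at most $d$, those below primes of bad reduction, and those below primes at which two points of $\Sigma$ collide.

Take $\mathfrak q$ from Lemma 3.1 and put $\nu=i_{\mathfrak q}(p,b)>0$. Extend $\mathfrak q$ to $\overline{\mathbb Q}$, and denote reduction by a bar. Let $\tau$ be an inertia element over $L(p)$ that generates tame inertia.

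*The action of $\tau$* (compare [Be]). Let $z\in f^{-i}(b)$ with $i\le k$, and let $e$ be the local degree of $f^i$ at $z$. In integral local parameters at $z$ and $b$, the map $f^i$ is $X^e$ times a unit power series, since no other point of $f^{-i}(b)$ reduces to $\bar z$.

The integer $e$ is prime to the residue characteristic. So, over the completed maximal unramified extension, a change of parameter turns $f^i$ into $X^e$. The vertices of depth $i$ that reduce to $\bar z$ become the $e$-th roots of an element of valuation $\nu$. Thus there are $e$ of them, and $\tau$ acts on them as the $\nu$-th power of an $e$-cycle.

In particular, $\tau$ moves the vertices of depth $j$ that reduce to $\bar\gamma$. If $\gamma$ is free, $\tau$ is a transposition at depth $j$. This proves (2).

*Condition (L1).* Let $j\ge\kappa$, and let $w$ be the unique vertex of depth $j-\kappa$ that reduces to $\bar b_\kappa$. If $e>1$, the path from $z$ to $b$ contains a critical point. It therefore passes later through $b_\kappa$, exactly $j-\kappa$ steps before its end. So every vertex of depth at most $k$ with $e>1$ is a strict descendant of $w$. This proves (L1). It also shows that the vertices of depth $k$ outside $T_w$ have distinct reductions.

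*Condition (L2).* Let $q$ be one of those vertices. If $\bar q$ is not postcritical for $\bar f$, then each level of $T_q$ reduces injectively, so $\tau$ is trivial on $T_q$.

The map $\bar f$ is separable and has at most $2d-2$ critical points. Moreover $\bar b$ has no period $\le k$, which implies:

$(\ast)$ *any forward orbit contains at most two points of $\bar f^{-k}(\bar b)$.*

Indeed, two visits to this set are more than $k$ steps apart. So every visit after the first lies on a cycle through $\bar b$, and that cycle contains only one point of $\bar f^{-k}(\bar b)$. This proves (L2).

Conjugating $\tau$ in the level-transitive group $G^p$ gives (1). ∎

## 4. Proof of Theorem A

Put $C=4\kappa$.

**Lemma 4.1.** *For deep $p$ and every $w\in T_p$ of depth $C$, the group $\operatorname{Rist}_{G^p}(w)'$ moves every vertex $C$ levels below $w$.*

*Proof.* Choose $t$ with $2^t>16d^2$, and apply Proposition 3.2 with $k=(6+t)\kappa$.

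First let $w$ be any vertex of depth at most $6\kappa$. Let $u$ lie $2\kappa$ levels below $w$, and let $w'$ be halfway between them. Choose $\tau_1$ localized at $w$ and moving $w'$, and $\tau_2$ localized at $w'$ and moving $u$. By Lemma 2.1(1), applied to the tree truncated at depth $k$, the commutator $[\tau_1,\tau_2]$ moves $u$. Both elements are localized at $w$. Let $Q_1,Q_2$ be their exceptional sets in (L2) for $w$.

Let $H\le G^p$ be the subgroup that fixes all vertices of $T_w$ of depth at most $k$. Let $q\notin T_w$ have depth $k$, and let $q_i$ be its ancestor of depth $(6+i)\kappa$. For $0\le i<t$, an element localized at $q_i$ and moving $q_{i+1}$ lies in $H$ and fixes $q_i$. So the $H$-orbit of $q$ has at least $2^t$ points.

Since $|Q_1||Q_2|<2^t$, some $g\in H$ has $Q_1\cap gQ_2=\emptyset$. Then $\tau_1$ and $g\tau_2g^{-1}$ have disjoint supports outside $T_w$, so their commutator lies in $\operatorname{Rist}_{G^p}(w)$. On $T_w$ it agrees with $[\tau_1,\tau_2]$ down to depth $k$, so it moves $u$.

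Thus $\operatorname{Rist}_{G^p}(w)$ moves every vertex $2\kappa$ levels below $w$. Use this at depths $4\kappa$ and $6\kappa$, and apply Lemma 2.1(1) once more. ∎

**Lemma 4.2.** *For deep $p$ and every $w\in T_p$ whose depth is a positive multiple of $C$, the group $\operatorname{Rist}_{G^p}(w)$ moves every vertex $C$ levels below $w$.*

*Proof.* Depth $C$ is covered by Lemma 4.1. Suppose the claim holds for $w$, and let $w'$ lie $C$ levels below $w$. The group $\operatorname{Rist}_{G^p}(w)$ is normal in $G^w$ and moves $w'$. By Lemma 2.1(2) it contains $\operatorname{Rist}_{G^w}(w')'$. This subgroup is supported in $T_{w'}$, so it lies in $\operatorname{Rist}_{G^p}(w')$. Now apply Lemma 4.1 at the vertex $w$. ∎

*Proof of A(1).* By Lemma 4.2, $G^p$ is weakly branch and $|G^p[(i+1)C]|\ge2^{d^{iC}}$ for all $i\ge1$. Since $\log|W[n]|\asymp d^n$, the assertions follow. ∎

*Proof of A(2).* Fix $k$ and take $p$ deep. Let $F_j$ be the proportion of elements of $G^p$ that fix a vertex of depth $j$.

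A transposition in $G^p[j]$ must swap two siblings. By Proposition 3.2(2) and transitivity, for $j\le k$ the transpositions generate a normal subgroup $N=\prod_B\operatorname{Sym}(B)$. The blocks $B$ partition depth $j$ into sets of siblings. They have a common size, which is at least $2$ and divides $d$.

Suppose $h$ fixes $y$ vertices of depth $j-1$. Then it stabilizes at most $dy$ blocks. A random element of $hN$ acts on those blocks by independent uniform permutations. So it has no fixed point at depth $j$ with probability at least $3^{-dy}$.

The mean of $y$ over $G^p$ is $1$. By Markov's inequality, $0<y\le2/F_{j-1}$ with probability at least $F_{j-1}/2$. Therefore
$$F_{j-1}-F_j\ \ge\ \tfrac12F_{j-1}\,3^{-2d/F_{j-1}}\qquad(1\le j\le k).$$
It follows that $\operatorname{FPP}(G^p)\le F_k\le\varepsilon_k$, where $\varepsilon_k$ depends only on $k$ and $d$ and tends to $0$. Lemma 2.2 and eventual stability finish the proof. ∎

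If $d$ is prime, the blocks above have size $d$. So, if $f$ has a free critical point and $d$ is prime, then for each fixed $k$,
$$G^p[k]=W[k]\quad\text{for deep }p.\tag{4.1}$$

**Lemma 4.3.** *Assume (4.1). Let $H=G^p$, where $p$ is any vertex that is not postcritical, possibly the root. Suppose there is $C_1$ such that, for all deep $w$ with level in a fixed class modulo $C$, the group $\operatorname{Rist}_H(w)$ moves every vertex $C_1$ levels below $w$. Then $\dim H=1$.*

*Proof.* Fix $k$. For large $n$, write $n=m+C_1+j$, where $k\le j<k+C$ and depth $m$ lies in the given class of levels.

For $w$ of depth $m$, the image of $\operatorname{Rist}_H(w)$ is normal in $G^w[C_1+j]=W[C_1+j]$. By Lemma 2.1(2) it contains a product of $d^{C_1}$ copies of $W[j]'$. The abelianization of $W[j]$ has order $2^j$. Hence
$$\log|H[n]|\ge d^{\,n-j}\bigl(\log|W[j]|-j\log2\bigr).$$
Since $\log|W[j]|=\frac{d^j-1}{d-1}\log d!$, we get $\dim H\ge1-O(kd^{-k})$. Let $k\to\infty$. ∎

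Lemmas 4.2 and 4.3 prove A(3).

## 5. Wild ramification along a backward orbit

From now on $f=x^2+c$ and $c_i=f^i(0)$. Let $v$ be the valuation of $\overline{\mathbb Q}_2$ with $v(2)=1$.

In this section $E/\mathbb Q_2$ is finite and $c\in\mathcal O_E$. The sequence $(x_n)$ is a backward orbit, meaning $f(x_{n+1})=x_n$, and $x_0\in E$ is not periodic. Put $E_n=E(x_n)$.

**Lemma 5.1.**

1. *If $(y_n)$ is a backward orbit with $\liminf v(x_n-y_n)>0$, then $y_n=x_n$ for all $n$.*
2. *For each nonzero $Q\in\overline{\mathbb Q}_2[X]$, the valuation $v(Q(x_n))$ tends to the least valuation of a coefficient of $Q$.*
3. *For large $n$ the extension $E_n/E_{n-1}$ is quadratic. Its involution $\sigma$ satisfies $v(\sigma y-y)\ge v(y)+\theta_n$ for all $y\in E_n$, where $\theta_n\to1$.*

*Proof.* (1) Either all $x_n$ are integral, or $v(x_n)=2^{-n}v(x_0)<0$. We have
$$x_{n-1}-y_{n-1}=(x_n-y_n)\bigl(2x_n-(x_n-y_n)\bigr).$$
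So $v(x_{n-1}-y_{n-1})\ge v(x_n-y_n)+\eta$ for a fixed $\eta>0$ and all large $n$. These valuations must therefore be infinite.

(2) If $x_0$ is not integral, put $z_n=1/x_n$.

Otherwise, note that $\bar f$ permutes every finite extension of the residue field of $E$. So the residues $\bar x_n$ lie in that field and have some period $P$ in $n$. Let $b_n\in E$ be their Teichmüller lifts, and put $z_n=x_n-b_n$. If $v(z_n)\ge v(\pi_E)$ for all $n$, then (1) gives $x_n=x_{n+P}$, and $x_0$ is periodic. So $v(z_n)<v(\pi_E)$ for some $n$. From then on we use the congruence $z_{n+1}^2\equiv z_n \pmod{\pi_E}$.

In both cases, $v(z_n)>0$ and $v(z_{n+1})=v(z_n)/2$ for large $n$. This proves (2) for linear $Q$, and hence for all $Q$.

(3) The normalized valuation of $z_n$ in $E_n$ is a positive integer, and it is eventually non-increasing. So it is eventually a constant $m$, and from then on $E_n/E_{n-1}$ is ramified quadratic. Discard initial terms and enlarge $E$ so that this holds from the start.

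Let $\pi_n$ be a uniformizer of $E_n$, and put $\delta_n=v(\sigma\pi_n-\pi_n)$. The two terms of $\sigma\pi_n-\pi_n=\operatorname{Tr}\pi_n-2\pi_n$ have different valuations, so
$$\delta_n\le1+v(\pi_n).\tag{5.1}$$
The required inequality holds with $\theta_n=\delta_n-v(\pi_n)$, as one sees on units and on $\pi_n$. It remains to prove that $\delta_n\to1$.

The different of $E_n/E$ has valuation $D_n=\delta_1+\dots+\delta_n$. For $2^n>m$, write $z_n=g(\pi_n)$ with $g\in\mathcal O_E[X]$ of degree less than $2^n$. The nonzero terms of $g(\pi_n)$ have distinct valuations, so the first unit coefficient of $g$ is in degree $m$. The nonzero terms of $g'(\pi_n)$ also have distinct valuations, so
$$v(g'(\pi_n))\le v(m)+v(z_n).\tag{5.2}$$

*Step 1: $D_n\to\infty$.* Fix $j$ with $2^j>m$. Take an embedding of $E_n$ over $E_{n-j}$, and write $z_i^*$ and $\pi^*$ for the images of $z_i$ and $\pi_n$. In both cases of (2), $z^*_{i-1}-z_{i-1}$ is congruent modulo $2$ to a unit times $(z_i^*-z_i)^2$. Hence $v(z_n^*-z_n)\ge2^{-j}$.

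By Weierstrass preparation, $g(X)-z_n$ is a unit power series times $\prod_{i=1}^m(X-\xi_i)$. So each of the $2^j$ conjugates $\pi^*$ satisfies $v(\pi^*-\xi_i)\ge2^{-j}/m$ for some $i$. Two conjugates share the same $i$, and their difference has valuation at least $2^{-j}/m$. Therefore $D_n-D_{n-j}\ge2^{-j}/m$ for all large $n$.

*Step 2: $\delta_n\to1$.* The module $\Omega_n=\Omega_{\mathcal O_{E_n}/\mathcal O_E}$ is generated by $\mathrm d\pi_n$, and its annihilator is the different. Comparing lengths in the standard exact sequence shows that $\mathcal O_{E_n}\otimes\Omega_{n-1}\to\Omega_n$ is injective.

By (5.2) and Step 1, $\mathrm dz_{n_0}\ne0$ for some $n_0$. Now $\mathrm dz_{n-1}=\mu_n\,\mathrm dz_n$, where $\mu_n=2x_n$ in the integral case and $\mu_n=2z_n/(1+cz_n^2)^2$ otherwise. In both cases $\mu_n\in2\mathcal O_{E_n}$. Hence $2^{n-n_0}\Omega_n\ne0$, and so $D_n>n-n_0$.

The numbers $1+v(\pi_n)-\delta_n$ are nonnegative by (5.1). We have just shown that their sum is finite, since $\sum v(\pi_n)<\infty$. So $\delta_n\to1$. ∎

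If $u=y^2$ with $y\in E_n^\times$, then $\sigma u/u-1=(\sigma y/y-1)(\sigma y/y+1)$. By Lemma 5.1(3),
$$v(\sigma u/u-1)\ge2-o(1)\quad\text{uniformly for squares }u\in E_n^\times.\tag{5.3}$$

For the rest of this section, let $f$ be PCF with $c\ne0,-2$. Then $c$ is an algebraic integer, and $r\ge2$.

**Lemma 5.2.** *We have $v(c)<1$. If $1\le i<i'\le r$ and $\bar c_i=\bar c_{i'}$, then $v(c_{i'}-c_i)$ is a number $\rho_i\in(0,2)$ that depends only on $i$. These numbers are distinct for distinct $i$.*

*Proof.* Let $k$ be the period of $0$ under the permutation $\bar f$. Then $\bar c_i=\bar c_{i'}$ exactly when $k\mid i'-i$. For $i\ge0$ put $\rho_i=v(c_{i+k}-c_i)>0$. We have $\rho_{i+1}=\rho_i+v(c_{i+k}+c_i)$. So $\rho_i$ increases strictly until it becomes infinite, which happens because the orbit is finite. Consequently $v(c_{i+lk}-c_i)=\rho_i$ for all $l\ge1$.

If $\rho_0=\infty$, then $r=k>1$, the number $c$ is a unit, and the $\bar c_i$ are distinct.

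Otherwise let $s$ be the last index with $\rho_s<\infty$. Then $c_{s+k}=-c_s$, so $s\ge1$ and $\rho_s=1+v(c_s)$. If $k\nmid s$, then $c$ is a unit and $\rho_s=1$.

If $k\mid s$, then $2\rho_0=\rho_1\le\rho_s=1+\rho_0$. Equality forces $s=k=1$, which gives $c=-2$. So $v(c)\le\rho_0<1$ and $\rho_s<2$. ∎

For nonempty $I\subset\{1,\dots,r\}$ put $P_I(X)=\prod_{i\in I}(X-c_i)$.

**Proposition 5.3.** *For large $n$, no $P_I(x_n)$ is a square in $E_n$.*

*Proof.* Write $x=x_n$, so that $\sigma x=-x$. We use Lemma 5.1(2) throughout.

First suppose that $\bar P_I$ has a root of odd multiplicity, so that its derivative is nonzero. For $u=P_I(x)$,
$$\frac{\sigma u}{u}=\prod_{i\in I}\Bigl(1-\frac{2x}{x-c_i}\Bigr)=1-\frac{2xP_I'(x)}{P_I(x)}+\bigl(\text{terms of valuation}\ge2-o(1)\bigr).$$
Thus $v(\sigma u/u-1)\to1$, and (5.3) shows that $u$ is not a square.

Otherwise, split $I$ into pairs $i<i'$ with $\bar c_i=\bar c_{i'}$. Up to a square, $P_I(x)$ equals
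$$u=\prod_{\text{pairs}}\Bigl(1+\frac{c_{i'}-c_i}{x-c_{i'}}\Bigr).$$
Let $\rho<2$ be the least of the distinct numbers $\rho_i$ that occur. Then $v(u-1)\to\rho$ and $v(\sigma u-u)\to\rho+1$.

Suppose $u=y^2$ for infinitely many $n$. The factors of $u-1=(y-1)(y+1)$ differ by $2$, and their product has valuation less than $2$. So $v(y-1)\to\rho/2$. Lemma 5.1(3), applied to $y-1$, gives $v(\sigma y-y)\ge1+\rho/2-o(1)$. It follows that $v(\sigma y+y)\ge1$. Multiplying the two factors gives $\rho+1\ge2+\rho/2$, which contradicts $\rho<2$. ∎

## 6. PCF quadratic polynomials

Let $f$ be PCF with $c\ne0,-2$, and let $\alpha$ be neither periodic nor postcritical. Since $c$ is an algebraic integer, $(f,\alpha)$ is eventually stable. Define $0\le s<r$ by $c_{r+1}=c_{s+1}$. Either $s=0$ and $r\ge2$, or $s>0$ and $r\ge3$.

Label vertices by binary words. Let $\epsilon$ swap the two halves of the tree, and let $(g,h)$ act by $g$ and $h$ on the halves. We use the following results of Pink [Pi]. After a suitable labelling, $\Gamma$ is topologically generated by $a_1,\dots,a_r$, where

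* if $s=0$: $a_1=(a_r,1)\epsilon$, and $a_i=(a_{i-1},1)$ for $i>1$;
* if $s>0$: $a_1=\epsilon$, $a_{s+1}=(a_s,a_r)$, and $a_i=(a_{i-1},1)$ otherwise.

The group $\Gamma$ contains an odometer, that is, an element transitive on every level. We have $A/\Gamma=\operatorname{Gal}(F/K)$ with $F\subset K(\mu_{2^\infty})$. If $s=0$, then $F=K(\mu_{2^\infty})$ and $\Gamma^{\rm ab}\cong\mathbb Z_2^r$.

The recursions give $\Gamma^p=\Gamma$ for all $p$. The group $G\le A$ is a decomposition group at $t=\alpha$, so it maps onto $A/\Gamma$.

For $B\le W$, let $\Pi_mB$ be the product of copies of $B$ acting below the vertices of level $m$. Put $\gamma_3=[\Gamma,\Gamma']$. The branching properties below are of a familiar kind (see [Pi]); we prove the precise forms we need.

**Lemma 6.1.**

1. *If $s>0$, there is $k$ such that $B=\Gamma(k)$ satisfies $\Pi_mB=\Gamma(k+m)$ for all $m$. Moreover $B'$ is open in $\Gamma$.*
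2. *If $s=0$, then $B=\Gamma'\neq1$ satisfies $\Pi_mB=\Gamma(m)'$ for all $m$. Moreover $B'\supset\Pi_2\gamma_3$.*
3. *For infinitely many $n$, some element of $\Gamma(n)$ swaps the children of exactly one of two siblings of level $n$.*

*In particular $\Gamma$ is weakly branch, and every $A/\Pi_mB$ is virtually solvable.*

*Proof when $s>0$.* The $a_i$ are involutions, by induction on the level. Let $N$ be the normal closure of the $a_i$ with $i\ne s,r$. For these $i$ we have $(a_i,1)\in\Gamma$, so $N\times N\le\Gamma$. Also $(a_sa_r)^4\in N$, by the following three cases.

* If $s=1$, then $a_1a_r=\epsilon(a_{r-1},1)$ has order $4$.
* If $s\ge2$ and $r=s+1$, then $a_sa_r=(a_{s-1}a_s,a_r)$. The element $a_{s-1}a_s$ has the same order as $a_1a_2$, namely $4$.
* If $s\ge2$ and $r\ge s+2$, then $a_s$ commutes with $\epsilon a_r\epsilon$, and $\epsilon\in N$.

So $[\Gamma:N]\le8$. Choose $k$ with $B=\Gamma(k)\le N$. Then $\Pi_mB=\Gamma(k+m)$ by induction.

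Since $B$ is finitely generated, $B'$ is open provided that every continuous homomorphism $\chi:B\to\mathbb Z_2$ vanishes. Let $e$ be the exponent of $\Gamma/B$, and fix $g\in B$ and $j\ge1$. For each cycle $O$ of $g$ on level $j$, choose $w\in O$. Let $h_O$ agree with $g^{e|O|}$ on $T_w$ and be trivial elsewhere. Then $h_O\in\Pi_jB=\Gamma(k+j)$, and
$$g^{2^je}=\prod_O\ \prod_{0\le i<|O|}g^i\,h_O^{2^j/|O|}\,g^{-i}.$$
Hence $e\chi(g)=\sum_O\chi(h_O)\in\chi(\Gamma(k+j))$. Letting $j\to\infty$ gives $\chi(g)=0$.

For (3), note that $a_i$ acts on level $i$ as a transposition, so $\Gamma[3]=W[3]$ has order $2^7$. From $N\times N\le\Gamma$ we get $|\Gamma[n+1]|\ge|\Gamma[n]|^2/4$. So $\log_2|\Gamma[n]|\ge5\cdot2^{n-3}$ for $n\ge3$. If (3) failed, we would have $\log_2|\Gamma[n]|\le2^{n-1}+O(1)$.

*Proof when $s=0$.* Read indices modulo $r$. We have $a_1^2=(a_r,a_r)$. By induction on $m$, some power $g_j$ of $a_j$ lies in $\Gamma(m)$ and has the following form. It acts as $a_{j-m}$ below each word $w_1\cdots w_m$ such that $w_l=0$ for all $l\not\equiv j$, and trivially below the other words. Taking $j=m+1$ proves (3).

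For $j\not\equiv j'$, the element $[g_j,g_{j'}]$ acts as $[a_{j-m},a_{j'-m}]$ below $0^m$ and trivially elsewhere. The $g_j$ also show that $\Gamma(m)^{0^m}=\Gamma$. Taking conjugates gives $\Gamma(m)'\supset\Pi_m\Gamma'$, and the reverse inclusion is clear.

For $i\ge2$, the element $[a_1,a_i]$ acts below $0$ as $a_{i-1}^{-1}$. So $(\Gamma')^0$ contains $a_1,\dots,a_{r-1}$, as well as $\Gamma'$. Hence $(\Gamma')^{00}$ contains $(\Gamma')^0$, and it contains $a_r$ because $a_1^2=(a_r,a_r)$. So $(\Gamma')^{00}=\Gamma$. Taking commutators with $\Pi_2\Gamma'\le\Gamma'$ gives $\Gamma''\supset\Pi_2\gamma_3$. ∎

Let $\mathbb L\supset K(\mu_{2^\infty})$ be algebraic over $K$. The splitting field $\Omega$ of all the $f^n-t$ over $\mathbb L(t)$ has Galois group $\Gamma$. By Hensel's lemma at $t=\infty$,
$$\Omega\subset\bigcup_n\mathbb L((t^{-1/2^n})),\tag{6.1}$$
and each root of $f^n-t$ has leading term $\zeta t^{1/2^n}$ with $\zeta\in\mu_{2^n}$.

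**Proposition 6.2.** *For every open $U\le G$, we have $U^p\supset\Gamma$ for deep $p$.*

*Proof.* Choose a finite extension $L/K$ containing $\sqrt{-1}$ whose absolute Galois group maps into $U$. Put $\mathbb L=L(\mu_{2^\infty})$.

A quadratic subextension of $\Omega/\mathbb L(t)$ is non-constant and unramified outside the $c_i$ and $\infty$. By (6.1) it is generated by some $\sqrt{P_I(t)}$. Every proper closed subgroup of the pro-$2$ group $\Gamma$ lies in a subgroup of index $2$. So, as in [BGJT], $U^p\supset\Gamma$ as soon as no $P_I(p)$ is a square in $\mathbb L(p)$.

The property $U^p\supset\Gamma$ passes to descendants. By compactness, it is enough to prove it for some vertex on each end $x$.

Embed $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_2$. By Proposition 5.3, for each fixed finite $L'/K$, no $P_I(x_n)$ is a square in $L'(x_n)$ for large $n$. Take $L'=L$ and $I\subset\{1,2\}$. It follows that $f^2-x_n$ has Galois group $W[2]$ over $L(x_n)$ for all $n\ge n_0$.

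By Lemma 2.3, every abelian extension of $L(x_{n_0})$ inside $\bigcup L(x_n)$ lies in $L(x_{n_0+1})$. So the $2$-power roots of unity in $\bigcup L(x_n)$ form a finite group, with generator $\zeta$ say.

For large $n$, the procyclic extension $\mathbb L(x_n)/L(x_n)$ has the unique quadratic subextension $L(\sqrt\zeta,x_n)$. If $P_I(x_n)$ is a square in $\mathbb L(x_n)$, it is therefore a square in that field. Taking $L'=L(\sqrt\zeta)$ excludes this for large $n$. ∎

**Lemma 6.3.** *If $\Gamma\le H\le A$, then $\operatorname{FPP}(H)=0$.*

*Proof.* We use Jones's martingale method [J1]. Let $g$ be a random element of a fixed coset of $\Gamma$, and let $Y_n$ be its number of fixed vertices on level $n$.

Each vertex $w$ of level $n$ defines a linear form $\lambda_w$ on the $\mathbb F_2$-space $\Gamma(n)/\Gamma(n+1)$. It records whether the children of $w$ are swapped. The $2^n$-th power of an odometer shows that $\lambda_w\ne0$.

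So, given $g$ modulo $\Gamma(n)$, each fixed vertex contributes $0$ or $2$ to $Y_{n+1}$ with equal probability. Thus $Y_n$ is a nonnegative integer-valued martingale, and it is almost surely eventually constant.

The relation $\lambda_w=\lambda_{w'}$ is invariant under an odometer. Its classes are therefore the sets of descendants of the vertices of some level. For $n$ as in Lemma 6.1(3), the classes are singletons, and the contributions are pairwise independent.

For these $n$, the conditional variance of $Y_{n+1}$ is $Y_n$, while $|Y_{n+1}-Y_n|\le Y_n$. So if $Y_n=y>0$, then $Y_{n+1}\ne y$ with conditional probability at least $1/y$. There are infinitely many such $n$, so the eventual value is almost surely $0$. ∎

*Proof of Theorem D.* Suppose first that $\alpha$ is not periodic. Then $(f,\alpha)$ is eventually stable by [JL]. If $f$ is not PCF, apply Theorem A(2). If $f$ is PCF, apply Proposition 6.2 to the vertices of one deep level, which are not postcritical. Lemma 6.3 gives $\operatorname{FPP}(G^p)=0$ for deep $p$, and Lemma 2.2 applies.

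Now let $\alpha$ lie on a cycle $Z$. We may assume that $\beta$ has infinite orbit, since otherwise the set of primes is finite. Discard the primes of bad reduction and those at which $\beta$ is congruent to a point of $Z$.

At any other prime, an orbit that enters the reduction of $Z$ must first meet the reduction of $f^{-1}(Z)\setminus Z$. This is a finite set of non-periodic points of $K$, so the first case applies. ∎

## 7. Independence of branches

In this section $c\ne0,-2$, the pair $(f,\alpha)$ is eventually stable, and $\alpha$ is not postcritical. The map $f$ may or may not be PCF. For every open $U\le G$,
$$U^p\text{ is weakly branch and }U^p[2]=W[2]\quad\text{for deep }p.\tag{7.1}$$
In the PCF case this follows from Proposition 6.2. Otherwise apply Theorem A and (4.1) over the fixed field of $U$.

**Proposition 7.1.** *Let $x,y$ be ends. If an open subgroup of the stabilizer $G_x$ fixes $y$, then $x=y$.*

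*Proof.* There is a finite $L/K$ such that all $y_m$ lie in $\bigcup L(x_n)$. Adjoin a deep $x_{n_0}$ to $L$. By (7.1) and Lemma 2.3, each $L(y_m)$ is one of the fields $L(x_n)$. Degrees eventually double in both towers. So there is $e\in\mathbb Z$ with $L(y_m)=L(x_{m+e})$ for large $m$.

Call this field $L_m$, and put $x_m'=x_{m+e}$. The involution of $L_m/L_{m-1}$ negates both $x_m'$ and $y_m$. Both $\sqrt{x'_m-c}$ and $\sqrt{y_m-c}$ generate $L_{m+1}$ over $L_m$, so
$$u_m=(x_m'-c)(y_m-c)\ \text{ is a square in }L_m.$$
We show that $x'_m=y_m$ for large $m$. Since $\alpha$ is not periodic, this forces $e=0$ and $x=y$.

*If $f$ is not PCF,* take the norm of $u_{m+j-1}$ down to $L_m$. This shows that $(c_j-x'_m)(c_j-y_m)$ is a square in $L_m$ for every $j\ge1$. If $x_m'\ne y_m$, then the genus $3$ curve
$$Y^2=(f^2(X)-x'_m)(f^2(X)-y_m)$$
has infinitely many $L_m$-points. This contradicts Faltings' theorem.

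*If $f$ is PCF,* pass to a completion of $L$ above $2$. Then
$$\frac{\sigma u_m}{u_m}=\Bigl(1-\frac{2x'_m}{x'_m-c}\Bigr)\Bigl(1-\frac{2y_m}{y_m-c}\Bigr).$$
By (5.3) and Lemma 5.1(2), the sum of $x'_m/(x'_m-c)$ and $y_m/(y_m-c)$ has valuation at least $1-o(1)$. So does their difference, which equals
$$\frac{c\,(y_m-x'_m)}{(x'_m-c)(y_m-c)}.$$
Hence $\liminf v(x'_m-y_m)\ge1-v(c)$, which is positive by Lemma 5.2. Apply Lemma 5.1(1). ∎

**Proposition 7.2.** *$\operatorname{Rist}_G(p)\ne1$ for every vertex $p$.*

*Proof.* Fix an end $x$ through $p$. Call a subgroup $M\le G$ with open normalizer *active* if $M^{x_n}\ne1$ for all $n$.

*Step 1: if $M_1$ and $M_2$ are active, so is $M_1\cap M_2$.* Let $U$ be an open subgroup that normalizes both, and let $q=x_n$ be deep. By (7.1) and Lemma 2.1(3), $M_i^q$ is infinite. So $(M_i\cap U)^q$ is nontrivial, and it contains $\operatorname{Rist}_{U^q}(w)'$ for deep $w$. The groups $(M_i\cap U)_q$ normalize each other. Therefore $(M_1\cap M_2)^q\supset\operatorname{Rist}_{U^q}(w)''\ne1$.

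Let $\operatorname{Fix}(q)\le G$ be the pointwise stabilizer of $T_q$. Let $Z$ be the set of ends $y$ for which no $\operatorname{Fix}(y_m)$ is active. This set is invariant under $G_x$.

*Step 2: $Z$ is finite if $f$ is not PCF.* Suppose three ends in $Z$ pass through distinct vertices $q_1,q_2,q_3$ of a level $m$. Choose $n$ with $\operatorname{Fix}(q_i)^{x_n}=1$ for all $i$.

Choose a finite set $S\ni2$ so that, outside $S$, the map $f$ has good reduction, level $m$ reduces injectively, and $\bar\alpha$ has no period $\le m$. Apply Lemma 3.1 with $b=c$ and $\ell=2$. For large $N$ it gives an inertia element $\tau$ over $K(x_N)$, at a prime outside $S$, that swaps the children $\pm\sqrt{x_N-c}$ of $x_N$.

This $\tau$ fixes level $m$. Since $\bar\alpha\ne\infty$, the argument for $(\ast)$ shows that at most two vertices of level $m$ have postcritical reduction. So $\tau\in\operatorname{Fix}(q_i)$ for some $i$. But $\tau$ fixes $x_n$ and acts nontrivially on $T_{x_n}$, a contradiction.

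*Step 3: $Z$ is finite if $f$ is PCF.* Choose a level $n_0$ on which every $G^w$ contains $\Gamma$. It is enough to show that two distinct ends $y,y'\in Z$ cannot pass through the same vertex $w$ of that level.

Suppose they do, and choose $m$ with $y_m\ne y'_m$. Let $H$ be the open subgroup of $G$ that fixes every vertex of level $m$ in $T_w$. Put $M_1=H\cap\operatorname{Fix}(y_m)$ and $M_2=H\cap\operatorname{Fix}(y'_m)$.

These groups are normal in $H$ and contain the kernel of $H\to H^w$. The image of $M_1M_2$ in $H^w$ contains $\Pi_{m-n_0}B$. So $H/M_1M_2$ is virtually solvable, by Lemma 6.1.

Choose $n$ with $M_1^{x_n}=M_2^{x_n}=1$, and put $U=H\cap G(n)$. The normal subgroup $(M_1\cap U)(M_2\cap U)$ has finite index in $M_1M_2$ and acts trivially on $T_{x_n}$. So $U^{x_n}$ is virtually solvable. This contradicts (7.1) and Lemma 2.1(3).

*Step 4.* Since $Z$ is finite and $G_x$-invariant, Proposition 7.1 gives $Z\subset\{x\}$. The ends that avoid $p$ form a compact set. So they are covered by finitely many subtrees $T_q$ with $\operatorname{Fix}(q)$ active. The intersection of these groups lies in $\operatorname{Rist}_G(p)$, and it is nontrivial by Step 1. ∎

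## 8. Proofs of Theorems B and C and Corollary E

*Proof of Theorem B.* Let $p$ run over one deep level. By Proposition 7.2, $\operatorname{Rist}_G(p)$ is a nontrivial normal subgroup of $G^p$. By Lemma 2.1(3),
$$\operatorname{Rist}_G(w)\supset\operatorname{Rist}_{G^p}(w)'\quad\text{for deep }w\in T_p.\tag{8.1}$$
If the depth of $w$ is a multiple of $C$, Lemmas 4.2 and 2.1(1) show that the right side moves every vertex $2C$ levels below $w$. Lemma 4.3 gives $\dim G=1$. ∎

*Proof of Theorem C.* The inclusion (8.1) holds for the same reason, and now $G^p\supset\Gamma$. So $G\supset\Pi_mB'$ for some $m$.

(1) If $s>0$, then $\Pi_mB'$ is open in $\Gamma$ by Lemma 6.1(1). Since $G$ maps onto $A/\Gamma$, it has finite index in $A$.

(2) If $s=0$, increase $m$ so that $G\supset N:=\Pi_m\gamma_3$, using Lemma 6.1(2). The group $\Gamma(m)/N$ is finitely generated and nilpotent, and $A/\Gamma\le\mathbb Z_2^\times$. So $A/N$ has a finite subnormal series with procyclic factors. Every element of $W[n]$ has order at most $2^n$. Hence $[A[n]:G[n]]\le[A[n]:N[n]]\le2^{O(n)}$.

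For the criterion, take $\mathbb L=K(\mu_{2^\infty})$. The maximal abelian pro-$2$ extension of $\overline K(t)$ unramified outside the $c_i$ and $\infty$ has group $\mathbb Z_2^r$. It is generated by the $2$-power roots of the $t-c_i$. Since $\Gamma^{\rm ab}\cong\mathbb Z_2^r$, these roots lie in $\Omega\overline K$, and by (6.1) they lie in $\Omega$. They generate the fixed field of $\Gamma'$.

Apply this at every $t'\in f^{-j}(t)$. Since $\Gamma(j)'=\Pi_j\Gamma'$, the group $\Gamma(j)^{\rm ab}$ is the Galois group of the Kummer extension given by the $2$-power roots of all the $t'-c_i$. By the leading terms at infinity, the only constants in the multiplicative group they generate are roots of unity. So $\Gamma(j)^{\rm ab}$ has $\mathbb Z_2$-rank $R_j(t)$.

The image of $G\cap\Gamma(j)$ in $\Gamma(j)^{\rm ab}$ is the Galois group of the specialized Kummer extension of $K_j(\mu_{2^\infty})$. By Kummer theory over number fields [Ri], its rank is $R_j(\alpha)$.

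If $G$ is open, the two ranks therefore agree for all $j$. Conversely, suppose they agree for $j=m$. Then $(G\cap\Gamma(m))/N$ has open image in the abelianization of the finitely generated nilpotent pro-$2$ group $\Gamma(m)/N$. Such a subgroup is open. So $G\cap\Gamma$ is open in $\Gamma$, and $G$ has finite index in $A$. ∎

*Proof of Corollary E.* We use the criterion of Hurder and Lukina recalled in [Lu, §2.4]. The action is stable if and only if each end has a neighbourhood $V$ such that every $g\in G$ that is trivial on a nonempty clopen subset of $V$ is trivial on $V$.

If $G^p$ is weakly branch for deep $p$, the rigid stabilizers in $G^p$ of the children of $p$ violate this condition. By Theorem A and Proposition 6.2, the action is therefore wild for non-PCF $f$, and for $x^2+c$ with $c\ne0,-2$.

For $c=0$ put $y=\alpha$, and for $c=-2$ write $\alpha=y+y^{-1}$. Choose compatible $2^n$-th roots $y_n$ of $y$ and compatible primitive $2^n$-th roots of unity $\zeta_n$. The vertices of level $n$ are the numbers $\zeta_n^ay_n$ in the first case, and $\zeta_n^ay_n+(\zeta_n^ay_n)^{-1}$ in the second. This identifies the ends with $\mathbb Z_2$, and $G$ acts by affine maps. An affine map that is trivial on a nonempty open set is the identity, so the action is stable. ∎
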